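\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{section}
\newlist{mylist}{enumerate}{1}
\setlist[mylist]{label=\textup{(\alph*)},itemsep=2pt,topsep=2pt}

\newcommand{\cO}{\mathcal{O}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fb}{\mathfrak{b}}\newcommand{\fc}{\mathfrak{c}}
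\newcommand{\fC}{\mathfrak{C}}\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fD}{\mathfrak{D}}\newcommand{\pb}{\overline{\mathfrak{p}}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\pD}{{}^{p}\mathcal{D}}\newcommand{\aD}{{}^{a}\mathcal{D}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\St}{\mathrm{St}}
\newcommand{\tn}{\mathrm{tn}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}

\title{Affine Springer theory on the whole loop Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

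\begin{document}
\begin{abstract}
We construct a perverse $t$-structure on equivariant $\ell$-adic sheaves on the whole loop Lie algebra of a reductive group, in equal and mixed characteristic and for every residue characteristic. It extends the $t$-structures which Bouthier--Kazhdan--Varshavsky and Nissan--Varshavsky defined on the regular semisimple compact locus in large characteristic. We show that the full affine Grothendieck--Springer sheaf and the full affine Springer sheaf are perverse, compute their Ext algebras, and determine exactly when all derived coinvariants of the former are perverse. We also extend the flatness of the Chevalley morphism between arc spaces to small primes.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\begin{para}{\bf The affine Grothendieck--Springer sheaf.}
Let $\cO$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $\kappa$ of characteristic $p\geq0$. Let $G$ be a connected reductive group over $\cO$, of rank $r$ and Coxeter number $h$, with Lie algebra $\fg$, maximal torus $T$, root system $R$ and extended affine Weyl group $\tW$. We write $\cL G$ and $\cL\fg$ for the loop spaces, which in mixed characteristic are formed with Witt vectors.

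Let $\fC\subset\cL\fg$ be the locus of compact elements, that is, those with integral image in $\fc=\fg/\!/G$. It contains the open loci $\fC_{\leq0}\subset\fC_\bullet$, where the discriminant is a unit, respectively non-zero, and the closed locus $\fC_\tn$ of topologically nilpotent elements. An Iwahori subgroup $I$ with Lie algebra $\fI$ gives rise to
\[
\pb\colon[\fI/I]\to[\fC/\cL G]\qquad\text{and}\qquad\cS:=\pb_!(\omega_{[\fI/I]})\in\cD([\fC/\cL G]).
\]
The $!$-restrictions of $\cS$ to these loci are denoted $\cS_{\leq0}$, $\cS_\bullet$, $\cS_\tn$ and $\cS_{\tn,\bullet}$.
\end{para}

\begin{para}{\bf Earlier results.}
Assume that $p=0$ or $p>2h$. In equal characteristic, Bouthier, Kazhdan and Varshavsky \cite{BKV} glued $t$-structures on $[\fC_\bullet/\cL G]$ and $[\fC_{\tn,\bullet}/\cL G]$ along the Goresky--Kottwitz--MacPherson (GKM) stratification. They proved that $\cS_\bullet$ and $\cS_{\tn,\bullet}$ are perverse, that $\cS_\bullet$ is the intermediate extension of $\cS_{\leq0}$, and that $\End(\cS_\bullet)\simeq\Ql[\tW]$. The main theorem of Nissan and Varshavsky \cite[Theorem 11.2]{NV} is the same statement in mixed characteristic. In equal characteristic, the derived coinvariants of $\cS_\bullet$ were shown to be perverse in \cite{BKV2}, after a conditional result of Bouthier \cite{Bo}.
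\end{para}

\begin{para}{\bf Goal.}
These results exclude small primes, and they only concern regular semisimple elements. It is asked in \cite[\S0.1.7(b) and \S0.5.2]{BKV} whether all of $\cD([\fC/\cL G])$ has a $t$-structure for which $\cS$ is perverse and is the intermediate extension of $\cS_\bullet$. We answer this question affirmatively, and remove the assumption on $p$ at the same time.
\end{para}

\begin{theorem}\label{T:main}
Let $\cO$, $p$ and $G$ be arbitrary.
\begin{mylist}
\item For $Y=\cL\fg$, $\fC$, $\fC_\bullet$, $\fC_{\leq0}$, $\fC_\tn$ or $\fC_{\tn,\bullet}$, the category $\cD([Y/\cL G])$ has a perverse $t$-structure (Definition~\ref{D:perv}), compatible with filtered colimits, closed pushforwards and open restrictions. If $p=0$ or $p>2h$, then on $\fC_\bullet$ it is the $t$-structure of \cite{BKV,NV}, and on $\fC_{\tn,\bullet}$ it is theirs shifted by $r$.
\item The sheaves $\cS$ and $\cS_\tn[r]$ are perverse. If $\fC_{\leq0}\neq\emptyset$, then $\cS$ is the intermediate extension of $\cS_{\leq0}$.
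\item There are natural isomorphisms of graded algebras
\[
\Ext^*(\cS,\cS)\simeq\Ext^*(\cS_\tn,\cS_\tn)\simeq\big(H^*(BT_\kappa,\Ql)\rtimes\tW\big)^{\mathrm{op}}.
\]
In particular, $\End(\cS)\simeq\End(\cS_\tn)\simeq\Ql[\tW]$.
\item If $\fC_\bullet\neq\emptyset$, then restriction to the regular semisimple locus is an equivalence on bounded below objects, and hence on perverse sheaves. So $\cS$ is both the intermediate extension and the $*$-extension of $\cS_\bullet$, and \textup{(c)} also holds for $\cS_\bullet$ and $\cS_{\tn,\bullet}$.
\item The derived coinvariants $\cS_V:=\cS\otimes^L_{\Ql[\tW]}V$ are perverse for all representations $V$ of $\tW$ if and only if either $p=0$, or $p$ is good for $G$ and $X^*(T)/\ZZ R$ has no $p$-torsion. In this case $V\mapsto\cS_V$ is exact and fully faithful.
\end{mylist}
\end{theorem}

The locus $\fC_{\leq0}$ is empty only when $p=2$ and some root lies in $2X^*(T)$, as for $\mathrm{Sp}_{2n}$. The locus $\fC_\bullet$ is empty only when, in addition, $K$ has characteristic $2$. The condition in (e) holds for $\mathrm{GL}_n$ and $\mathrm{PGL}_n$ for all $p$, and fails for $\mathrm{SL}_p$.

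A key input in \cite{BKV,NV} is the flatness of the Chevalley morphism $\chi\colon\fg\to\fc$ on arc spaces. Our construction does not need it, but we can improve it as well.

\begin{theorem}\label{T:flat}
Assume that $p$ is not a torsion prime for $G$ and that $\fC_\bullet\neq\emptyset$. Then the morphisms $\cL^+\fg\to\cL^+\fc$ and $\fI\to\cL^+\fc$ induced by $\chi$ are flat, and so are all their truncations.
\end{theorem}

This covers $\mathrm{GL}_n$ for every $p$. For $\cL^+\fg$ and $p=0$ the result is due to Eisenbud and Frenkel \cite[Appendix]{Mu}. For $p>2h$ it was proved by a global argument in \cite{BKV}, and transferred to mixed characteristic in \cite[Theorem 1.4]{NV}. Jets of the nilpotent cone of $\mathfrak{gl}_n$ in positive characteristic are also studied in \cite{AGKS}. Flatness can fail at torsion primes (Example~\ref{E:pgl2}).

\begin{para}{\bf Working without a stratification.}
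\begin{mylist}
\item To subsets $Z,Z'\subset\cL\fg$ defined at a finite level we attach the normalized dimension $\pair{Z}{Z'}$ of $Z\times_{[\cL\fg/\cL G]}Z'$. A sheaf is declared to lie in $\pD^{\geq0}$ if its $!$-restriction to every $Z$ lies in degrees $\geq-\pair ZZ$. The perversity of $\cS$ then follows from $\pair\fI\fI=0$ and the inequality
\[
2\pair Z{Z'}\leq\pair ZZ+\pair{Z'}{Z'}.
\]
This replaces the codimension formula for GKM strata and the dimension formula for affine Springer fibers. These are needed only for the comparison with \cite{BKV,NV}.
\item Part (d) comes from an elementary estimate on the locus where the discriminant is highly divisible. It is the categorical form of local integrability proposed in \cite[\S0.5.2]{BKV}.
\item For part (e) we show that the stalks of $\cS$ are induced from affine reflection subgroups of $\tW$. The theorem of Yun used in \cite{BKV2} is not needed.
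\end{mylist}
\end{para}

\begin{para}{\bf Relation to other work.}
Deducing semi-smallness from the dimension of the Steinberg variety is classical, and defining a $t$-structure by bounds on local cohomology is in the spirit of Gabber \cite{Ga}. Part (c) is an affine version of a theorem of Borho and MacPherson \cite{BM}. Its proof is the standard localization argument for convolution algebras; see \cite{CG}, and \cite{Va} for the affine Steinberg variety over $\mathbb C$. The proof of Theorem~\ref{T:flat} adapts the equidimensionality arguments of Spaltenstein \cite{Sp} and Kazhdan--Lusztig \cite{KL}.

For loop groups, which we do not treat, He, Heleodoro and Zhu \cite{HHZ} have recently put a $t$-structure on the subcategory of tame character sheaves. They classify its simple objects by modules over twisted group algebras, a counterpart of the last assertion of (e).
\end{para}

\begin{para}{\bf Organization of the paper.}
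Section~\ref{S:not} fixes notation and Section~\ref{S:dim} contains the dimension estimates. The $t$-structure is constructed in Section~\ref{S:t} and compared with the earlier one in Section~\ref{S:comp}. Sections~\ref{S:perv}, \ref{S:ext} and \ref{S:coinv} treat perversity, the Ext algebra and coinvariants. Section~\ref{S:main} assembles the proof of Theorem~\ref{T:main}, and Appendix~\ref{S:flat} proves Theorem~\ref{T:flat}.
\end{para}

\section{Loop spaces and sheaves}\label{S:not}

\begin{para}{\bf Conventions.}
\begin{mylist}
\item If $p>0$, all schemes and stacks over $\kappa$ are perfect, as in \cite[\S\S2--4]{NV}. Then \emph{pfp} means perfectly finitely presented, and \emph{smooth} means perfectly smooth. If $p=0$, pfp means finitely presented, and we identify a stack with its reduction. Neither perfection nor reduction affects the category of sheaves. A \emph{variety} is a separated pfp scheme over $\kappa$.
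\item Let $\varpi$ be a uniformizer and $\val$ the valuation. Let $[\,\cdot\,]\colon\kappa\to\cO$ be the Teichm\"uller lift, which for $\cO=\kappa[[\varpi]]$ is the inclusion of constants. It embeds $T_\kappa$ in $\cL^+T$. We write $\cL^+_n$ for arcs modulo $\varpi^n$.
\item We fix a prime $\ell\neq p$ and ignore Tate twists.
\end{mylist}
\end{para}

\begin{para}\label{P:flag}{\bf Lattices and the affine flag variety.}
\begin{mylist}
\item Let $B\supset T$ be the Borel subgroup defining $I$, and let $\fb\supset\ft$ be the Lie algebras. We regard $\cO$-lattices in $\fg(K)$ as closed subschemes of $\cL\fg$. Let $\tau\colon\fI\to\fb_\kappa\to\ft_\kappa$ be the projection, and $\fI^+:=\ker\tau$. We call $\fI^+$ and the $\varpi^m\fI$, $m\in\ZZ$, the \emph{standard lattices}.
\item Fix root subgroups $u_\alpha$ with tangent vectors $e_\alpha$. For an affine root $a=\alpha+n$, with \emph{gradient} $\alpha$, put $e_a=\varpi^ne_\alpha$ and $u_a(z)=u_\alpha(\varpi^n[z])$. Then $\fI$ is spanned by $\ft(\cO)$ and the $e_a$ with $a>0$.
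\item For $w\in\tW$ let $\dot w$ be a lift to $G(K)$. The set $N(w)=\{a>0\mid w^{-1}a<0\}$ has $l(w)$ elements, where $l$ is the length. So for a standard lattice $\Lambda$, the lattice
\[
\Lambda^w:=\Lambda\cap\Ad_{\dot w}\Lambda
\]
has colength $l(w)$ in $\Lambda$ and contains $\Lambda\cap\ft(K)$. Moreover,
\begin{equation}\label{E:convex}
\fI^{wv}\subset\fI^w\quad\text{whenever}\quad l(wv)=l(w)+l(v).
\end{equation}
\item The affine flag variety $\Fl=\cL G/I$ is the union of the cells $\Fl^w=IwI/I$. Each cell is identified with $\mathbb A^{l(w)}$ by $(z_a)\mapsto\prod_{a\in N(w)}u_a(z_a)\dot w$. The letter $J$ denotes a finite subset of $\tW$ which is closed downwards in the Bruhat order. The union $\Fl^J$ of the corresponding cells is a proper variety (see \cite{Zhu,BS} for mixed characteristic), and $\Fl=\colim_J\Fl^J$. Let $\cL G^J$ be its preimage in $\cL G$.
\end{mylist}
\end{para}

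\begin{para}\label{P:chev}{\bf The Chevalley morphism.}
\begin{mylist}
\item The scheme $\fc=\Spec\cO[\fg]^G$ is of finite type \cite{Ses}, so $\fC=(\cL\chi)^{-1}(\cL^+\fc)$ is pfp-closed in $\cL\fg$. Let $\overline\chi\colon\fC\to\fc_\kappa$ be the reduction of $\chi$, so that $\fC_\tn=\overline\chi^{-1}(0)$.
\item On $\fI$ we have $\overline\chi=\pi\circ\tau$, where $\pi\colon\ft_\kappa\to\fc_\kappa$ is the restriction of $\chi$. The characteristic polynomial of a faithful representation shows that $\pi^{-1}(0)=\{0\}$. Hence $\fI\cap\fC_\tn=\fI^+$, and $\pi$ is finite, being homogeneous.
\item The discriminant $\fD\in\cO[\fg]^G$ is the coefficient of $z^r$ in $\det(z+\operatorname{ad}x)$. It restricts to $\prod_{\alpha\in R}d\alpha$ on $\ft$. For $Y\subset\cL\fg$, let $Y_{\leq n}$ be the pfp-open locus $\val\fD\leq n$, let $Y_{>n}$ be its complement, and put $Y_\bullet=\bigcup_nY_{\leq n}$.
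\item Over an algebraically closed field, $\fg$ is covered by the conjugates of $\fb$. So $\fD$ vanishes (modulo $\varpi$) if and only if its restriction to $\ft$ does. Thus each of $\fC_\bullet$ and $\fC_{\leq0}$ is either empty or meets $\ft(\cO)$.
\end{mylist}
\end{para}

\begin{para}\label{P:sheaves}{\bf Sheaves.}
We use the sheaf theory of \cite[\S5]{BKV} and \cite[\S10]{NV}, through the following properties.
\begin{mylist}
\item If $S=\lim S_n$ is a limit of varieties with affine transition maps, then $\cD(S)=\Ind\cD_c(S)$. Here $\cD_c(S)$ is the colimit of the constructible derived categories $\cD_c(S_n,\Ql)$ along $!$-pullbacks. The functor $\cD$ takes colimits of stacks to limits, and all pullbacks $f^!$ preserve colimits. For $f\colon\cX\to\cY$ we write $\cF|_\cX:=f^!\cF$.
\item If $f$ is ind-pfp-proper, then $f^!$ has a left adjoint $f_!$, which commutes with arbitrary $!$-pullbacks \cite[Proposition 5.3.7]{BKV}. This applies to $[Y/I]\to[Y/\cL G]$ for every $Y$ with an $\cL G$-action.
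\item Let $i$ be a pfp-closed embedding with open complement $j$. Then $j^!$ has a right adjoint $j_*$, which commutes with $!$-pullbacks. The functors $i_!$ and $j_*$ are fully faithful, and $i_!i^!\to\mathrm{id}\to j_*j^!$ is a fiber sequence \cite[\S5.4]{BKV}.
\end{mylist}
\end{para}

\section{Dimension theory}\label{S:dim}

\begin{para}{\bf Cylinders.}
Let $E$ be one of $\cL\fg$, $\cL G$, $\cL G\times\cL\fg$ and $\Fl\times\cL\fg$, and put $H_n=\ker(\cL^+G\to\cL^+_nG)$ for $n\geq1$.
\begin{mylist}
\item Let $E_n$ be obtained from $E$ by replacing $\cL\fg$ with $\cL\fg/\varpi^n\fI$ and $\cL G$ with $\cL G/H_n$. A \emph{cylinder} $Z\subset E$ is the preimage of a (quasi-compact) locally closed subvariety $Z_n\subset E_n$. A \emph{constructible set} is a finite union of cylinders.
\item We put $\dim Z:=\dim Z_n-d_n$. Here each factor $\cL\fg$ of $E$ contributes $\dim(\fI/\varpi^n\fI)$ to $d_n$, and each factor $\cL G$ contributes $\dim(I/H_n)$. The result is independent of $n$. We have $\dim\fI=\dim I=0$, $\dim\fI^+=-r$ and $\dim IwI=l(w)$.
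\item The projections of a product to its factors are defined at each finite level. So Chevalley's theorem and the usual results on dimensions of fibers apply to them.
\item Left translations preserve dimensions in $\cL G$. The maps $\Ad_g$, for $g\in G(K)$, preserve dimensions in $\cL\fg$, because $\det\Ad_g=1$.
\end{mylist}
\end{para}

Define $s,t\colon\cL G\times\cL\fg\to\cL\fg$ by $s(g,x)=x$ and $t(g,x)=\Ad_g^{-1}x$. The involution $\iota(g,x)=(g^{-1},\Ad_g^{-1}x)$ interchanges them.

\begin{lemma}\label{L:iota}
The involution $\iota$ preserves cylinders and their dimensions.
\end{lemma}

\begin{proof}
Cylinders are the pfp locally closed subschemes of the schemes $\cL G^J\times\varpi^{-m}\fI$, and $\iota$ maps each of the latter isomorphically onto a closed cylinder. This gives the first assertion.

Compute dimensions by projecting to $\cL G$. Since each $\Ad_g$ preserves dimensions, it remains to show that $\dim A=\dim A^{-1}$ for a cylinder $A\subset IwI$. The map $I\times I\to IwI$, $(a,b)\mapsto a\dot wb^{-1}$, is at finite level an orbit map of a transitive action. So taking preimages under it preserves codimension. Interchanging $a$ and $b$, we get $\codim_{IwI}A=\codim_{Iw^{-1}I}A^{-1}$. Finally, $l(w)=l(w^{-1})$.
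\end{proof}

\begin{definition}
For cylinders $Z,Z'\subset\cL\fg$, put $\Gamma(Z,Z'):=s^{-1}(Z)\cap t^{-1}(Z')$ and
\[
\pair Z{Z'}:=\sup\{\dim A\mid A\subset\Gamma(Z,Z')\text{ a cylinder}\}.
\]
This pairing is monotone in both arguments, and symmetric by Lemma~\ref{L:iota}.
\end{definition}

\begin{lemma}\label{L:pair}
Let $\Lambda$ be a standard lattice and $X\subset\Lambda$ an $I$-stable cylinder. Then
\[
\pair X\Lambda=\dim\Lambda-\min_{w\in\tW}\codim_{\Lambda^w}(X\cap\Lambda^w).
\]
In particular:
\begin{mylist}
\item $\pair\Lambda\Lambda=\dim\Lambda$;
\item $\pair{\tau^{-1}(S)}\fI=-\codim_{\ft_\kappa}S$ for every subvariety $S\subset\ft_\kappa$;
\item $\pair ZZ$ is an integer for every non-empty cylinder $Z$.
\end{mylist}
\end{lemma}

\begin{proof}
The fiber of $\Gamma(X,\Lambda)$ over $g\in i\dot wI$, with $i\in I$, is $\Ad_i(X\cap\Lambda^w)$. So the part over $IwI$ has dimension $l(w)+\dim(X\cap\Lambda^w)$. Since $l(w)=\dim\Lambda-\dim\Lambda^w$, we get the formula and (a). Part (b) holds because $\tau$ maps each $\fI^w$ onto $\ft_\kappa$. For (c), note that $Z$ lies in a standard lattice and that $\Gamma(Z,Z)\supset H_n\times Z$ for large $n$.
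\end{proof}

\begin{proposition}\label{P:CS}
Let $Z,Z'\subset\cL\fg$ be cylinders.
\begin{mylist}
\item If $A\subset\cL G\times Z$ is an irreducible cylinder, then
\[
\pair ZZ\geq\dim A+\dim s(A)-\dim t(A).
\]
\item We have $2\pair Z{Z'}\leq\pair ZZ+\pair{Z'}{Z'}$.
\end{mylist}
\end{proposition}

\begin{proof}
(a) The cylinder $\iota(A)$ is irreducible of dimension $\dim A$, and its image under $s$ is $t(A)$. Hence for every $\kappa$-point $x'$ of $t(A)$, the fiber
\[
F_{x'}=\{g'\in\cL G\mid(g',x')\in\iota(A)\}
\]
has dimension at least $e:=\dim A-\dim t(A)$.

Let $x$ be a $\kappa$-point of $s(A)$. Choose $g$ with $(g,x)\in A$, and put $x'=\Ad_g^{-1}x$. For $g'\in F_{x'}$ we have $\Ad_{gg'}^{-1}x=t(g',x')\in s(A)\subset Z$. So the fiber of $\Gamma(Z,Z)$ over $x$ contains $gF_{x'}$. All these sets lie in a single $\cL G^J$. Thus the cylinder $\Gamma(Z,Z)\cap(\cL G^J\times Z)$ has fibers of dimension at least $e$ over all of $s(A)$, and its dimension is at least $\dim s(A)+e$.

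(b) Let $A\subset\Gamma(Z,Z')$ be an irreducible cylinder. Apply (a) to $(A,Z)$ and to $(\iota(A),Z')$, and add the two inequalities.
\end{proof}

\begin{lemma}\label{L:poly}
Let $P\in\cO[x_1,\dots,x_N]$ have degree at most $d\geq1$ and non-zero reduction. For $n\geq1$, the locus $\val P\geq n$ has codimension at least $n/d$ in $\cL^+\mathbb A^N$.
\end{lemma}

\begin{proof}
After a linear change of coordinates, the top homogeneous part of the reduction of $P$ is non-zero at $(1,0,\dots,0)$. Then $P$ keeps a non-zero reduction when $x_2,\dots,x_N$ are specialized in $\cO$. So we may assume that $N=1$. By Gauss's lemma, $P=u\prod(x-\theta_i)\prod(1-\theta'_jx)$ over $\overline K$, with $\val u=0$, $\val\theta_i\geq0$ and $\val\theta'_j>0$. If $\val P(x)\geq n$, then $\val(x-\theta_i)\geq n/d$ for some $i$. So $x$ lies in one of at most $d$ cosets of $\varpi^{\lceil n/d\rceil}\cO$.
\end{proof}

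\begin{proposition}\label{P:disc}
Assume that $\fD\neq0$. For every cylinder $Z\subset\cL\fg$, we have $\pair{Z_{>n}}{Z_{>n}}\to-\infty$ as $n\to\infty$.
\end{proposition}

\begin{proof}
We may assume that $R\neq\emptyset$ and that $Z=\Lambda$ is a standard lattice. Write $\fD|_\ft$ in a basis of $\Lambda\cap\ft(K)$, and let $c<\infty$ be the least valuation of a coefficient. For each $w$, this basis extends to a basis of $\Lambda^w$. In that basis $\fD$ is a polynomial of degree $|R|$ with some coefficient of valuation $c$. By Lemma~\ref{L:poly}, $\codim_{\Lambda^w}(\Lambda^w)_{>n}\geq(n-c)/|R|$. This bound is independent of $w$, so Lemma~\ref{L:pair} gives $\pair{\Lambda_{>n}}\Lambda\leq\dim\Lambda-(n-c)/|R|$.
\end{proof}

\section{The perverse \texorpdfstring{$t$}{t}-structure}\label{S:t}

\begin{para}\label{P:std}{\bf The standard $t$-structure on a cylinder.}
Let $Z\subset\cL\fg$ be a cylinder, with projections $\pi_n\colon Z\to Z_n$. The map $Z_{n+1}\to Z_n$ is an affine space bundle of relative dimension $d_{n+1}-d_n$. So the functors $\pi_n^![2d_n]$ identify $\cD_c(Z)$ with the colimit of the $\cD_c(Z_n)$ along $*$-pullbacks.

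Hence the ordinary $t$-structures on the $Z_n$ induce a $t$-structure $(\cD^{\leq0}(Z),\cD^{\geq0}(Z))$ on $\cD(Z)$, compatible with filtered colimits. Ordinary stalks induce $t$-exact colimit-preserving functors $\cF\mapsto\cF_x$, for geometric points $x$ of $Z$. We need the following properties.
\begin{mylist}
\item For an inclusion of cylinders $\eta$, the functors $\eta^!$ and $\eta_*$ are left $t$-exact, as this holds at finite level. So if $Z$ is a finite disjoint union of cylinders $Z^i$, then $\cF\in\cD^{\geq m}(Z)$ if and only if $\cF|_{Z^i}\in\cD^{\geq m}(Z^i)$ for all $i$.
\item If $X\subset\Fl\times Z$ is a closed cylinder with projection $q\colon X\to Z$, then $q_!\omega_X\in\cD^{\geq-2\dim X}(Z)$. Indeed, $\omega_{X_n}$ lies in degrees $\geq-2\dim X_n$, and $q$ is proper. If $Z$ is a lattice, then $\omega_Z$ is concentrated in degree $-2\dim Z$.
\item We have $\bigcap_m\cD^{\geq m}(Z)=0$, since compact objects are bounded.
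\item A bounded below object lies in $\cD^{\geq m}(Z)$ if all its stalks lie in degrees $\geq m$. Indeed, suppose that a filtered colimit of constructible sheaves $\cF_i$ has zero stalks. For fixed $i$, the supports of the images of $\cF_i\to\cF_j$ form a decreasing system of constructible sets with empty intersection. One of them is empty, by compactness of the constructible topology. So the colimit is zero.
\end{mylist}
\end{para}

\begin{para}{\bf Admissible subfunctors.}
We call $Y\subset\cL\fg$ \emph{admissible} if it is the union of an increasing sequence of $\cL G$-stable pfp-open subfunctors $Y^n$ of an $\cL G$-stable pfp-closed subfunctor. All the loci in Theorem~\ref{T:main}(a) are admissible. In this section $Y$ is admissible.
\end{para}

\begin{lemma}\label{L:limits}
The functors $\cD([Y/\cL G])\to\cD(Z)$, $\cF\mapsto\cF|_Z$, for cylinders $Z\subset Y$, are jointly conservative and preserve limits and colimits.
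\end{lemma}

\begin{proof}
Since $Y$ is a filtered union of cylinders, only limits need an argument. Choose a standard lattice $\Lambda\supset Z$, and put $X=Y\cap\Lambda$ and $X^n=Y^n\cap\Lambda$. Pullback to $[X/I]$ has a left adjoint by \S\ref{P:sheaves}(b).

Next, $\cD([X/I])$ is the limit of the categories $\cD(I^k\times X^n)$, taken over $n$ and over the semi-simplicial bar construction. The transition functors are composed of pullbacks along pfp embeddings and along maps isomorphic to projections $I\times S\to S$, where $S=I^{k}\times X^n$. These pullbacks have left adjoints, given on constructible objects by $!$-pushforward at a sufficiently high finite level. This is independent of the level by smooth base change, and because $f_!f^!\simeq\mathrm{id}$ for an affine space bundle $f$.

So limits in $\cD([X/I])$ are computed termwise, and pullback to $X^n$ preserves them. Finally, $Z\to X^n$ is a pfp embedding for large $n$.
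\end{proof}

\begin{definition}\label{D:perv}
Let $\pD^{\geq0}([Y/\cL G])$ consist of those $\cF$ such that
\[
\cF|_Z\in\cD^{\geq-\pair ZZ}(Z)\quad\text{for every non-empty cylinder }Z\subset Y.
\]
\end{definition}

By \S\ref{P:std}(a) and monotonicity of the pairing, the condition for $Z$ follows from the conditions for the members of any finite partition of $Z$ into cylinders.

\begin{proposition}\label{P:t}
\begin{mylist}
\item The subcategory $\pD^{\geq0}([Y/\cL G])$ is closed under filtered colimits and is the non-negative part of a $t$-structure.
\item For a pfp-closed embedding $i$ of admissible subfunctors, $i_!$ is $t$-exact.
\item Let $j\colon U\to Y$ be the union of an increasing sequence of $\cL G$-stable pfp-open subfunctors. Then $j^!$ is $t$-exact, and its right adjoint $j_*$ is fully faithful and left $t$-exact.
\end{mylist}
Here $i$ and $j$ also denote the induced morphisms of quotient stacks.
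\end{proposition}

\begin{proof}
(a) The first assertion is clear. By Lemma~\ref{L:limits}, restriction to $Z$ has a left adjoint $\mathrm{Av}_Z$. Consider the objects $\mathrm{Av}_Z(\cG)$ with $\cG\in\cD_c(Z)\cap\cD^{\leq-\pair ZZ}(Z)$. By \cite[Proposition 1.4.4.11]{Lu}, the subcategory which they generate under colimits and extensions is the non-positive part of a $t$-structure. By adjunction, its non-negative part is $\pD^{\geq0}$.

(b) The functor $i^!$ is left $t$-exact by definition, so $i_!$ is right $t$-exact. Let $Y'$ be the source of $i$. By base change, $(i_!\cF)|_Z$ is the pushforward of $\cF|_{Z\cap Y'}$. So $i_!$ is left $t$-exact by \S\ref{P:std}(a) and monotonicity.

(c) Again $j^!$ is left $t$-exact by definition. Let $j_n\colon U^n\to Y$ be the given sequence. The argument of (b) shows that each $j_{n*}$ is left $t$-exact. We have $j_*\cF=\lim_nj_{n*}(\cF|_{U^n})$, and $\pD^{\geq0}$ is closed under limits. So $j_*$ is left $t$-exact, and $j^!$ is right $t$-exact. By Lemma~\ref{L:limits}, the same formula gives $(j_*\cF)|_Z\simeq\cF|_Z$ for cylinders $Z\subset U$. Hence $j^!j_*\simeq\mathrm{id}$.
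\end{proof}

Objects of the heart are called \emph{perverse}. A perverse sheaf is the \emph{intermediate extension} of its restriction to $U$ if it has no non-zero subobject or quotient whose restriction to $U$ vanishes.

\begin{theorem}\label{T:rs}
Assume that $\fD\neq0$, and let $j\colon Y_\bullet\to Y$ be the inclusion. Then for every $m$, the functors $j^!$ and $j_*$ are inverse equivalences between $\pD^{\geq m}([Y/\cL G])$ and $\pD^{\geq m}([Y_\bullet/\cL G])$.
\end{theorem}

\begin{proof}
Let $\cF\in\pD^{\geq0}([Y/\cL G])$, and let $\cG$ be the fiber of $\cF\to j_*j^!\cF$. By Proposition~\ref{P:t}(c), we have $\cG\in\pD^{\geq0}$ and $j^!\cG=0$, and it suffices to show that $\cG=0$. For every cylinder $Z\subset Y$ and every $n$, the object $\cG|_Z$ is the pushforward of $\cG|_{Z_{>n}}$. So it lies in degrees $\geq-\pair{Z_{>n}}{Z_{>n}}$. It vanishes by Proposition~\ref{P:disc} and \S\ref{P:std}(c).
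\end{proof}

\begin{remark}
It follows that an object with zero restriction to $Y_\bullet$ lies in $\pD^{\leq m}$ for all $m$. This is to be expected, since the complement of $Y_\bullet$ has infinite codimension: in the theory of \cite{BKV}, the same happens to objects supported at a point of $\mathbb A^\infty$.
\end{remark}

\section{Comparison with the glued \texorpdfstring{$t$}{t}-structure}\label{S:comp}

In this section $p=0$ or $p>2h$.

\begin{para}\label{P:GKM}{\bf Recollections} (see \cite[\S\S0.2--0.4]{BKV} and \cite[Theorem 9.3 and \S10]{NV}).
\begin{mylist}
\item Every placid stack carries a $!$-adapted $t$-structure, which we denote by $\aD$. On a variety of pure dimension $d$, an object $\cF$ lies in its heart when $\cF[-d]$ is classically perverse. Smooth pullbacks are $t$-exact, and equidimensional pullbacks are left $t$-exact \cite[Lemma 6.3.5]{BKV}.
\item The GKM strata $\fC_\lambda$ of $\fC_\bullet$ are indexed by classes of pairs $\lambda=(w,\mathbf r)$, where $w$ lies in the finite Weyl group and $\mathbf r\colon R\to\mathbb Q_{\geq0}$ records the valuations of the roots. Each $\fC_{\leq n}$ is a finite union of strata. The stack $\cY_\lambda=[\fC_\lambda/\cL G]$ is placid, and $\fI_\lambda=\fI\cap\fC_\lambda$ has pure codimension $b_\lambda$ in $\fI$.
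\item The morphism $\pb_\lambda\colon[\fI_\lambda/I]\to\cY_\lambda$ is surjective, locally pfp-representable, universally open and equidimensional of relative dimension $\delta_\lambda$.
\item In the $t$-structure of \cite{BKV,NV} on $[\fC_\bullet/\cL G]$, an object $\cF$ is non-negative when $\cF|_{\cY_\lambda}\in\aD^{\geq-b_\lambda-\delta_\lambda}$ for all $\lambda$. On $[\fC_{\tn,\bullet}/\cL G]$, the number $b_\lambda$ is replaced by $b_\lambda-r$.
\end{mylist}
\end{para}

\begin{para}{\bf Two remarks on cylinders.}
\begin{mylist}
\item Let $X\subset\cL\fg$ be a cylinder of pure dimension $d$. Then $\aD^{\leq0}(X)$ is generated by the objects $\cG[d+\dim Z]$, where $\cG$ is a constructible sheaf supported on a closed cylinder $Z\subset X$. Therefore
\begin{equation}\label{E:adapted}
\cF\in\aD^{\geq m}(X)\iff\cF|_Z\in\cD^{\geq m-d-\dim Z}(Z)\text{ for all cylinders }Z\subset X.
\end{equation}
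For arbitrary $X$, the forward implication holds with $d=\dim X$.
\item For a constructible complex $\cF$ on a variety and a geometric point $x$, let $\cF(x)$ be the dual of the stalk at $x$ of the Verdier dual of $\cF$. This is compatible with $!$-pullbacks. So it extends to a colimit-preserving functor for any geometric point $x$ of any stack, which depends only on the isomorphism class of $x$. If $x$ lies over the generic point of an irreducible cylinder $Z$, a check at finite level gives
\begin{equation}\label{E:fiber}
(\cF|_Z)_x\simeq\cF(x)[2\dim Z].
\end{equation}
\end{mylist}
\end{para}

\begin{lemma}\label{L:detect}
An object $\cF\in\cD(\cY_\lambda)$ lies in $\aD^{\geq0}$ if and only if $\cF|_{\fI_\lambda}$ does.
\end{lemma}

\begin{proof}
Pullback along the smooth covering $\fI_\lambda\to[\fI_\lambda/I]$ is $t$-exact and conservative, and $\pb_\lambda^!$ is left $t$-exact. It remains to show that $\pb_\lambda^!\cF\in\aD^{\geq0}$ implies $\cF\in\aD^{\geq0}$.

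Pass to a smooth affine chart of the target and to an affine \'etale chart of the source which surjects onto it. Then $\pb_\lambda$ becomes the base change $X\to Y$, along a pro-smooth map $Y\to Y_0$, of a surjective equidimensional morphism of varieties $f\colon X_0\to Y_0$. Generic smoothness holds both for perfect varieties and in characteristic zero. So we can stratify $Y_0$ by irreducible subvarieties $S_0$, each of some pure codimension $c$, such that an open subset $S'_0\subset f^{-1}(S_0)$ is smooth and surjective over $S_0$. By equidimensionality, $S'_0$ has pure codimension $c$ in $X_0$. Let $S\subset Y$ and $S'\subset X$ be the preimages.

For an embedding $\eta$ of pure codimension $c$, the functors $\eta^![-c]$ and $\eta_*[c]$ are left $t$-exact. So $\cF|_{S'}\in\aD^{\geq-c}$, hence $\cF|_S\in\aD^{\geq-c}$, and the $*$-pushforward of $\cF|_S$ to $Y$ lies in $\aD^{\geq0}$. Now $\cF|_Y$ is a finite extension of these pushforwards.
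\end{proof}

\begin{theorem}\label{T:comp}
For $\cF\in\cD(\cY_\lambda)$, the following conditions are equivalent:
\begin{mylist}
\item $\cF\in\aD^{\geq-b_\lambda-\delta_\lambda}(\cY_\lambda)$;
\item $\cF|_Z\in\cD^{\geq-\dim Z-\delta_\lambda}(Z)$ for all cylinders $Z\subset\fI_\lambda$;
\item $\cF|_Z\in\cD^{\geq-\pair ZZ}(Z)$ for all cylinders $Z\subset\fC_\lambda$.
\end{mylist}
Consequently, the non-negative parts of the $t$-structures of \cite{BKV,NV} are $\pD^{\geq0}([\fC_\bullet/\cL G])$ and $\pD^{\geq r}([\fC_{\tn,\bullet}/\cL G])$.
\end{theorem}

\begin{proof}
The last assertion follows from the equivalence, because a cylinder in $\fC_\bullet$ meets finitely many strata. Conditions (a) and (b) are equivalent by Lemma~\ref{L:detect} and \eqref{E:adapted}. For $Z\subset\fI_\lambda$ we have $\pair ZZ\leq\pair Z\fI\leq\dim Z+\delta_\lambda$, so (c) implies (b). Now assume (a) and (b). Fix a non-empty cylinder $Z\subset\fC_\lambda$, and put $n=-\pair ZZ$.

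\emph{Step 1: there is an $N$ such that $\cF|_{Z'}\in\cD^{\geq-N-\dim Z'}$ for all cylinders $Z'\subset Z$.} Choose $m\geq0$ such that $Z\subset X:=\fC_\lambda\cap\varpi^{-m}\fI$. Multiplication by $\varpi^m$ maps $\fC_{(w,\mathbf r)}$ to $\fC_{(w,\mathbf r+m)}$, and exhibits $[X/I]\to\cY_\lambda$ as a base change of $\pb_{(w,\mathbf r+m)}$. Universally open equidimensional morphisms are stable under base change. So $\cF|_X$ is bounded below for $\aD$, and \eqref{E:adapted} gives the claim.

\emph{Step 2: if $Z'\subset Z$ is an irreducible cylinder, the generic stalk of $\cF|_{Z'}$ lies in degrees $\geq n$.} The affine Springer fiber over the generic point of $Z'$ has dimension $\delta_\lambda$. So there is an irreducible cylinder $A\subset\Gamma(Z',\fI)$ of dimension $\dim Z'+\delta_\lambda$ which dominates $Z'$. Let $Z''$ be the closure of $t(A)$ in $\fI_\lambda$. The images $x'$ and $x''$ of a geometric generic point of $A$ under $s$ and $t$ are generic in $Z'$ and $Z''$. They are isomorphic as points of $\cY_\lambda$, so $\cF(x')\simeq\cF(x'')$.

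By (b) and \eqref{E:fiber}, $\cF(x'')$ lies in degrees $\geq\dim Z''-\delta_\lambda$. So $(\cF|_{Z'})_{x'}$ lies in degrees at least
\[
\dim Z''-\delta_\lambda-2\dim Z'=-\big(\dim A+\dim s(A)-\dim t(A)\big).
\]
This is at least $n$ by Proposition~\ref{P:CS}(a).

\emph{Step 3: $\cF|_{Z'}\in\cD^{\geq n}$ for every cylinder $Z'$ closed in $Z$.} By Step 1, this holds when $\dim Z'$ is sufficiently negative, and we use induction on $\dim Z'$. Again by Step 1, $\cF|_{Z'}$ is bounded below. Suppose that its lowest non-zero cohomology sheaf $\mathcal H$ sits in degree $m<n$. By Step 2, $\mathcal H$ has zero stalks at the generic points of $Z'$. So every map from a constructible sheaf to $\mathcal H$ factors through a constructible sheaf $\cG$ supported on a closed cylinder $Z''$ of smaller dimension. But $\Hom(\cG,\mathcal H)=\Hom(\cG[-m],\cF|_{Z''})=0$ by induction. Hence $\mathcal H=0$, a contradiction.
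\end{proof}

\section{Perversity of the Springer sheaves}\label{S:perv}

From now on $p$ is arbitrary, and $\cY:=[\cL\fg/\cL G]$.

\begin{para}{\bf Notations.}
For a closed $I$-stable cylinder $X\subset\cL\fg$, let $\cS(X)\in\cD(\cY)$ be the $!$-pushforward of $\omega_{[X/I]}$. By Proposition~\ref{P:t}(b), we may regard sheaves on pfp-closed substacks of $\cY$ as sheaves on $\cY$. Then $\cS=\cS(\fI)$, and $\cS_\tn=\cS(\fI^+)$ by base change and \S\ref{P:chev}(b).
\end{para}

\begin{lemma}\label{L:lower}
For every cylinder $Z$, we have $\cS(X)|_Z\in\cD^{\geq-2\pair ZX}(Z)$. Consequently, $\cS(X)\in\pD^{\geq-\pair XX}$.
\end{lemma}

\begin{proof}
We have $Z\times_\cY[X/I]=\Gamma(Z,X)/I\subset\Fl\times Z$. Its intersections with the $\Fl^J\times Z$ are closed cylinders of dimension at most $\pair ZX$. By base change, $\cS(X)|_Z$ is the filtered colimit of the pushforwards of their dualizing complexes. So the first assertion follows from \S\ref{P:std}(b), and the second from Proposition~\ref{P:CS}(b).
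\end{proof}

\begin{lemma}\label{L:upper}
Let $\Lambda$ be a standard lattice and $n\in\ZZ$. Consider the objects $\cG\in\cD([\Lambda/I])$ with $\cG|_\Lambda\in\cD^{\geq n}(\Lambda)$. On such objects, $\RHom(\omega_{[\Lambda/I]},-)$ commutes with filtered colimits and takes values in degrees $\geq n+2\dim\Lambda$.
\end{lemma}

\begin{proof}
The complex $\RHom(\omega,\cG)$ is the totalization of a cosimplicial complex with terms
\[
\RHom_{I^k\times\Lambda}(\omega,\cG|_{I^k\times\Lambda})\simeq H^*(T_\kappa^k,\Ql)\otimes\RHom(\omega_\Lambda,\cG|_\Lambda).
\]
Since $\omega_\Lambda$ is compact and sits in degree $-2\dim\Lambda$, both assertions hold for each term. Totalization preserves lower bounds, and commutes with filtered colimits in the presence of a uniform lower bound.
\end{proof}

\begin{theorem}\label{T:perv}
\begin{mylist}
\item For every standard lattice $\Lambda$, the sheaf $\cS(\Lambda)[-\dim\Lambda]$ is perverse. In particular, $\cS$ and $\cS_\tn[r]$ are perverse.
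\item Let $U\subset\fC$ be an $\cL G$-stable pfp-open subfunctor which meets $\ft(\cO)$. Then $\cS$ is the intermediate extension of its restriction to $[U/\cL G]$.
\end{mylist}
\end{theorem}

\begin{proof}
(a) Put $d=\dim\Lambda=\pair\Lambda\Lambda$. By Lemma~\ref{L:lower}, $\cS(\Lambda)\in\pD^{\geq-d}$. If $\cF\in\pD^{\geq0}$, then $\cF|_\Lambda\in\cD^{\geq-d}$. By adjunction and Lemma~\ref{L:upper}, $\RHom(\cS(\Lambda),\cF)$ lies in degrees $\geq d$. This means that $\cS(\Lambda)\in\pD^{\leq-d}$.

(b) Let $i$ be the embedding of the complement of $U$, and put $X=\fI\smallsetminus U$. Each $\fI^w$ is irreducible and contains $\ft(\cO)$, so $X\cap\fI^w$ has positive codimension in it. By Lemma~\ref{L:pair}, $\pair XX\leq-1$.

Let $\cF$ be a perverse sheaf on $[\fC/\cL G]$ which vanishes on $U$. Since $i_!i^!\cS=\cS(X)\in\pD^{\geq1}$, we have $\Hom(\cF,\cS)=\Hom(\cF,\cS(X))=0$. On the other hand, $\cF|_\fI$ is the pushforward of $\cF|_X$, so it lies in $\cD^{\geq1}(\fI)$. Hence $\Hom(\cS,\cF)=0$ by Lemma~\ref{L:upper}.
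\end{proof}

\section{The Ext algebra}\label{S:ext}

Let $\Lambda$ be $\fI$ or $\fI^+$, and put $\cX=[\Lambda/I]$ and $\mathcal E=\Ext^*(\cS(\Lambda),\cS(\Lambda))$. Let $A=H^*(BT_\kappa,\Ql)$, with fraction field $Q$. We write $H^T_*$ for $T_\kappa$-equivariant Borel--Moore homology. Fundamental classes of perfect varieties are defined only up to a non-zero scalar, which will not matter.

\begin{para}\label{P:St}{\bf The Steinberg variety.}
\begin{mylist}
\item Put $\St=\Gamma(\Lambda,\Lambda)/I\subset\Fl\times\Lambda$, so that $[\St/I]=\cX\times_\cY\cX$. Let $\St^w$ and $\St^J$ be its parts over $\Fl^w$ and $\Fl^J$.
\item Write points of $\Fl^w$ as $u\dot w$, as in \S\ref{P:flag}(d). The map $(u\dot w,x)\mapsto(u\dot w,\Ad_u^{-1}x)$ is a $T_\kappa$-equivariant automorphism of $\Fl^w\times\Lambda$, which takes $\St^w$ to $\Fl^w\times\Lambda^w$. So $\St^w$ is an affine space at each high level, and $\dim\St^w=\dim\Lambda$.
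\item For a closed $I$-stable cylinder $X\subset\Fl\times\Lambda$ with projection $q\colon[X/I]\to\cX$, put $E(X)=\Ext^*(\omega_\cX,q_!\omega)$. Pullback along an affine space bundle is fully faithful, so $E(X)$ can be computed at a finite level. There $I$ acts through an extension of $T_\kappa$ by a connected unipotent group. Hence $E(X)=H_*^T(X_n)$ for large $n$, graded so that cycles of normalized dimension $\dim\Lambda$ have degree $0$.
\item By adjunction, base change and Lemma~\ref{L:upper}, we have $\mathcal E=\colim_JE(\St^J)$. The required uniform bound comes from $\dim\St^J=\dim\Lambda$. The paving in (b) shows that $\mathcal E$ is a free $A$-module, with a basis of degree $0$ formed by the classes $\psi_w$ of the closures of the $\St^w$.
\end{mylist}
\end{para}

\begin{para}\label{P:rho}{\bf Restriction to the origin.}
\begin{mylist}
\item Let $z\colon BT_\kappa\to\cY$ be given by $0\in\cL\fg$, and put $M=\Ext^*(\omega,z^!\cS(\Lambda))$. By base change, $z^!\cS(\Lambda)=\colim_JR\Gamma(\Fl^J,\omega)$. The transition maps are split injective, since the cells contribute even shifts of $\omega$ and $A$ is even. So $M$ contains $M_0:=\colim_JH^T_*(\Fl^J)$.
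\item The fixed points of $T_\kappa$ in $\Fl$ are the points $\dot wI$. By the localization theorem, their classes $[w]$ form a basis of $Q\otimes_AM_0$. We identify this space with $Q\rtimes\tW$ by $f[w]\mapsto fw$.
\item The algebra $\mathcal E$ acts $A$-linearly on $M$. Put $\rho(\phi):=\phi([1])$. The class $[1]$ is the restriction to the origin of the unit $\omega_\cX\to\cS(\Lambda)|_\cX$. So on $E(\St^J)$ the map $\rho$ is the $A$-linear composition
\[
E(\St^J)\to E(\Fl^J\times\Lambda)\simeq H^T_*(\Fl^J).
\]
The last isomorphism is inverse to pullback, and is given by restriction to any $T_\kappa$-fixed point of $\Lambda$. In particular, $\rho$ takes values in $M_0\subset Q\rtimes\tW$.
\item Conjugation by $\dot w$ defines an automorphism of $BT_\kappa$ over $\cY$. It induces a $w$-semilinear automorphism of $M$, which commutes with $\mathcal E$ and acts on $M_0$ by left translation on $\Fl$. Therefore $\phi(f[w])=fw\cdot\rho(\phi)$. It follows that $\rho\colon\mathcal E^{\mathrm{op}}\to Q\rtimes\tW$ is a homomorphism of algebras.
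\end{mylist}
\end{para}

\begin{lemma}\label{L:tri}
\begin{mylist}
\item We have $\rho(\psi_w)\in c_ww+\sum_{v<w}Qv$ for some $c_w\in\Ql^\times$.
\item If $\sigma$ is a simple reflection, then $\rho(\psi_\sigma)\in c_\sigma\sigma+\Ql$.
\end{mylist}
\end{lemma}

\begin{proof}
(a) The class $\rho(\psi_w)$ is supported on the closure of $\Fl^w$, and the coefficient of $w$ can be read off on the open cell. So we must compare the classes of $\St^w$ and of $\{\dot w\}\times\Lambda$ in $\Fl^w\times\Lambda$. The automorphism of \S\ref{P:St}(b) takes them to $\Fl^w\times\Lambda^w$ and $\{\dot w\}\times\Lambda$. In Teichm\"uller coordinates, $T_\kappa$ acts linearly and both are coordinate subspaces. In both cases the normal weights are the gradients of the elements of $N(w)$. So the two classes are non-zero and agree up to a non-zero scalar.

(b) Write $\rho(\psi_\sigma)=c_\sigma[\sigma]+f[1]\in H_0^T(\mathbb P^1)$. Pushing forward to a point gives $c_\sigma+f\in H^T_0(\mathrm{pt})=\Ql$.
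\end{proof}

\begin{theorem}\label{T:ext}
The map $\rho$ is an isomorphism of graded algebras $\mathcal E^{\mathrm{op}}\simeq A\rtimes\tW$. The restriction map $\Ext^*(\cS,\cS)\to\Ext^*(\cS_\tn,\cS_\tn)$ is an isomorphism.
\end{theorem}

\begin{proof}
By Lemma~\ref{L:tri}, $\rho$ is injective, and its image contains $A$, the elements of length zero and the simple reflections. So each $w\in\tW$ has a preimage $\phi_w$. By Lemma~\ref{L:tri}(a), the only maximal element occurring in the expansion of $\phi_w$ in the basis $\{\psi_v\}$ is $w$, and
\[
\phi_w\in c_w^{-1}\psi_w+\sum_{v<w}A\psi_v.
\]
Hence the $\phi_w$ form an $A$-basis of $\mathcal E$, which proves the first assertion. Since $z$ factors through $[\fC_\tn/\cL G]$, the restriction map commutes with the two maps $\rho$. This proves the second.
\end{proof}

\section{Derived coinvariants}\label{S:coinv}

\begin{para}\label{P:coinv}{\bf The sheaves $\cS_V$.}
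We now take $\Lambda=\fI$. The elements $\phi_w$ define a right action of $\tW$ on $\cS$, which is automatically coherent because $\cS$ is perverse. So $\cS_V=\cS\otimes^L_{\Ql[\tW]}V$ is defined for every representation $V$. If $V$ is projective, then $\cS_V$ is a summand of a direct sum of copies of $\cS$, hence perverse. Every $V$ has a projective resolution of length at most $r$. Therefore $\cS_V\in\pD^{\geq-r}\cap\pD^{\leq0}$.
\end{para}

\begin{para}{\bf Elementary correspondences.}
\begin{mylist}
\item Let $\sigma$ be the reflection in a simple affine root $a$ with gradient $\alpha$. The closure of $\Fl^\sigma$ is a projective line, on which $[1:z]$ corresponds to $u_{-a}(z)I$. For $x\in\fI$, let $x_a$ be the reduction of the coefficient of $e_a$. A rank one computation shows that over this line, $\St$ is given by
\begin{equation}\label{E:line}
z_1\cdot\big(d\alpha(\tau(x))\,z_0\pm x_az_1\big)=0.
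\end{equation}
\item Let $C_\sigma\subset\St$ be the closed cylinder on which the second factor vanishes. It is the union of $\St^\sigma$ and $\{(I,x)\mid d\alpha(\tau(x))=0\}$, so it is $I$-stable.
\item For $\sigma$ of length zero, put $C_\sigma=\St^\sigma$. By a \emph{generator} we mean a simple reflection or an element of length zero.
\end{mylist}
\end{para}

\begin{lemma}\label{L:supp}
For every generator $\sigma$, the element $\phi_\sigma$ lies in the image of $E(C_\sigma)\to\mathcal E$.
\end{lemma}

\begin{proof}
This is clear if $l(\sigma)=0$. Otherwise $\phi_\sigma$ is a linear combination of $\psi_\sigma$ and $\psi_1$. If $d\alpha$ vanishes on $\ft_\kappa$, then $C_\sigma=\St^\sigma\cup\St^1$ and we are done. If not, choose $y\in\ft(\cO)$ such that $d\alpha(y)$ is a unit. This is a $T_\kappa$-fixed point, and the fiber of $C_\sigma$ over it is the single point $\dot\sigma I$. By \S\ref{P:rho}(c), $\rho(\psi_\sigma)$ is a multiple of $\sigma$. So $\phi_\sigma$ is a multiple of $\psi_\sigma$.
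\end{proof}

\begin{remark}
In the setting of \cite{BKV,NV}, $\pb$ is a $\tW$-torsor over $\fC_{\leq0}$, and there $C_\sigma$ is the graph of $\sigma$. So $\phi_\sigma$ restricts to a multiple of the deck transformation. The multiple is $1$, since both preserve the counit $\cS\to\omega$; for $\phi_\sigma$ this can be checked on $[1]\in M$, because $\Hom(\cS,\omega)=\Ql$. Thus our action extends theirs.
\end{remark}

\begin{para}\label{P:blocks}{\bf A partition of affine Springer fibers.}
Let $\gamma$ be a geometric point of $\fI$, and let $\Fl_\gamma=\{gI\mid\Ad_g^{-1}\gamma\in\fI\}$. We write $g$ for the point $gI$.
\begin{mylist}
\item The set $R_\gamma=\{\alpha\in R\mid d\alpha(\tau(\gamma))=0\}$ is a root subsystem. Let $r_\gamma$ be its rank. Let $W_\gamma\subset\tW$ be generated by the reflections in the affine roots with gradient in $R_\gamma$. This is the affine Weyl group of $R_\gamma$, so it contains $\ZZ R_\gamma^\vee\simeq\ZZ^{r_\gamma}$ with finite index.
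\item Define $\beta\colon\Fl_\gamma\to W_\gamma\backslash\tW$ by $\beta(g)=W_\gamma w$ for $g\in\Fl^w$. For such $g$ we have $\tau(\Ad_g^{-1}\gamma)=w^{-1}\tau(\gamma)$.
\item For $g,g'\in\Fl_\gamma$, write $g\sim_\sigma g'$ if $(g^{-1}g'I,\Ad_g^{-1}\gamma)\in C_\sigma$. This is a closed relation.
\item Let $w=\sigma_1\cdots\sigma_k$ be a product of generators with $l(w)=\sum l(\sigma_j)$, and let $g=i\dot w\in\Fl_\gamma$ with $i\in I$. By \eqref{E:convex}, the points $g_j=i\dot\sigma_1\cdots\dot\sigma_j$ lie in $\Fl_\gamma$. They satisfy $1=g_0\sim_{\sigma_1}g_1\sim_{\sigma_2}\cdots\sim_{\sigma_k}g_k=g$.
\end{mylist}
\end{para}

\begin{lemma}\label{L:beta}
\begin{mylist}
\item If $g\sim_\sigma g'$, then $\beta(g')=\beta(g)\sigma$.
\item The map $\beta$ is locally constant.
\end{mylist}
\end{lemma}

\begin{proof}
(a) Let $g\in\Fl^w$. If $g'\in\Fl^{w\sigma}$, there is nothing to prove. Otherwise $\sigma$ is a simple reflection and $g'\in\Fl^w$. It suffices to show that $d\alpha(w^{-1}\tau(\gamma))=0$, since then $w\sigma w^{-1}\in W_\gamma$. If $g'=g$, this is the definition of $C_\sigma$. If $g'\neq g$, then $w\sigma<w$, and the line of type $\sigma$ through $g$ and $g'$ has one point in $\Fl^{w\sigma}$. That point lies in $\Fl_\gamma$ by \eqref{E:convex}. So the quadratic form \eqref{E:line} for $x=\Ad_g^{-1}\gamma$ has three zeros, and vanishes identically.

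(b) Fix $w=\sigma_1\cdots\sigma_k$ as in \S\ref{P:blocks}(d). The chains $1=g_0\sim_{\sigma_1}\cdots\sim_{\sigma_k}g_k$ in $\Fl_\gamma$ form a proper variety, so their endpoints form a closed set. This set contains $\Fl_\gamma\cap\Fl^w$, and by (a) the map $\beta$ equals $W_\gamma w$ on it. Hence the fibers of $\beta$ in each $\Fl_\gamma\cap\Fl^J$ are closed. They are finite in number, so they are also open.
\end{proof}

\begin{proposition}\label{P:induced}
Let $Z$ be a cylinder, $x$ a geometric point of $Z$, and $N=(\cS|_Z)_x$. If $x$ is not conjugate to a point of $\fI$, then $N=0$. If $x$ is conjugate to $\gamma\in\fI$, then the fibers of $\beta$ give a decomposition
\[
N=\bigoplus_{c\in W_\gamma\backslash\tW}N_c\qquad\text{with}\qquad\phi_w(N_c)=N_{cw}.
\]
In particular, each $H^i(N)$ is induced from $W_\gamma$, and $\Tor_j^{\tW}(H^i(N),V)=0$ for all $V$ and all $j>r_\gamma$.
\end{proposition}

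\begin{proof}
Let $f\colon X\to Z$ be ind-pfp-proper and $\cG\in\cD(X)$. By proper base change, a partition of the fiber $X_x$ into open and closed subsets splits the stalk $(f_!\cG)_x$ into a direct sum, and the stalk is zero if $X_x$ is empty. The splitting is functorial in $\cG$ and compatible with proper pushforward over $Z$. Apply this to $q\colon\widetilde Z=Z\times_\cY\cX\to Z$, whose fiber over $x$ is either empty or identified with $\Fl_\gamma$. By Lemma~\ref{L:beta}(b), we obtain the decomposition.

Let $\sigma$ be a generator. Let $C\subset\widetilde Z\times_Z\widetilde Z$ be the base change of $[C_\sigma/I]\subset\cX\times_\cY\cX$, with projections $q_1,q_2$. By Lemma~\ref{L:supp} and base change, $\phi_\sigma|_Z$ is a composition
\[
q_!\omega_{\widetilde Z}\to q_!q_{1!}\omega_C=q_!q_{2!}\omega_C\to q_!\omega_{\widetilde Z},
\]
in which both arrows are obtained by applying $q_!$ to morphisms on $\widetilde Z$. The first takes $N_c$ to the summand corresponding to $\{\beta\circ q_1=c\}\subset C_x$. By Lemma~\ref{L:beta}(a), this subset equals $\{\beta\circ q_2=c\sigma\}$. So the second arrow takes that summand to $N_{c\sigma}$.

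The last assertion follows from Shapiro's lemma and \S\ref{P:blocks}(a).
\end{proof}

\begin{theorem}\label{T:coinv}
The following conditions are equivalent:
\begin{mylist}
\item $\cS_V$ is perverse for every representation $V$ of $\tW$;
\item linearly independent roots have linearly independent differentials on $\ft_\kappa$;
\item $p=0$, or $p$ is good and $X^*(T)/\ZZ R$ has no $p$-torsion.
\end{mylist}
When they hold, the functor $V\mapsto\cS_V$ is exact and fully faithful.
\end{theorem}

\begin{proof}
(b)$\Leftrightarrow$(c). We may assume that $p>0$. A subgroup of $X^*(T)$ generated by roots has a basis consisting of roots. So (b) says that $X^*(T)/\ZZ R'$ has no $p$-torsion for any $R'\subset R$. The prime $p$ is good exactly when no $\ZZ R/\ZZ R'$ has $p$-torsion \cite[I.4]{SS}. Now use the exact sequence
\[
0\to\ZZ R/\ZZ R'\to X^*(T)/\ZZ R'\to X^*(T)/\ZZ R\to0.
\]

(b)$\Rightarrow$(a). By \S\ref{P:coinv}, we must show that $\cS_V\in\pD^{\geq0}$. Let $S_k\subset\ft_\kappa$ be the closed locus on which the differentials of some $k$ linearly independent roots vanish. By (b), it has codimension at least $k$. Since $\pi$ is finite, $\pi(S_k)$ is closed and $\pi^{-1}\pi(S_k)$ has codimension at least $k$. Put $\fC^k=\overline\chi^{-1}(\pi(S_k))$ and $X^k=\fI\cap\fC^k$. By Lemma~\ref{L:pair}(b), $\pair{X^k}{X^k}\leq-k$.

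The sheaf $\cS_V$ is supported on $\fC^0$, so it suffices to consider cylinders $Z\subset\fC^k\smallsetminus\fC^{k+1}$. By base change and Lemma~\ref{L:lower},
\[
\cS|_Z=\cS(X^k)|_Z\in\cD^{\geq k-\pair ZZ}(Z).
\]
If $\gamma\in\fI$ is conjugate to a geometric point of $Z$, then $r_\gamma\leq k$. So by Proposition~\ref{P:induced}, all stalks of $\cS_V|_Z$ lie in degrees $\geq-\pair ZZ$. As $\cS_V|_Z$ is bounded below, we conclude by \S\ref{P:std}(d).

(a)$\Rightarrow$(b). Suppose that the differentials of $k$ linearly independent roots cut out a subspace $S\subset\ft_\kappa$ of codimension $m<k$. Let $\gamma$ be a geometric generic point of $Z=\tau^{-1}(S)$, so that $r_\gamma>m$. By Lemma~\ref{L:pair}(b), $\pair ZZ\leq\pair Z\fI=-m=\dim Z$. In particular, $\dim\Fl_\gamma=0$. So $N=(\cS|_Z)_\gamma$ is $H_0(\Fl_\gamma,\Ql)$, placed in degree $2m$.

We claim that $\beta^{-1}(W_\gamma)$ is a single point. Otherwise it contains some $g\in\Fl^w$ with $1\neq w\in W_\gamma$. Since $W_\gamma$ acts simply transitively on its own alcoves, a reduced gallery from the base alcove to its $w$-translate crosses a wall with gradient in $R_\gamma$. At the corresponding step of the chain in \S\ref{P:blocks}(d), the form \eqref{E:line} has $d\alpha(\tau(x))=0$ and has a zero with $z_1\neq0$. So it vanishes identically, and $\Fl_\gamma$ contains a line. This is a contradiction.

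By Proposition~\ref{P:induced}, the restriction of $H_0(\Fl_\gamma,\Ql)$ to $L=\ZZ R_\gamma^\vee$ therefore has a one-dimensional direct summand $\epsilon$. Let $V$ be the representation of $\tW$ induced from the character $\epsilon$ of $L$. Then $N\otimes^L_{\tW}V$ has the direct summand $\epsilon\otimes^L_L\epsilon[-2m]$, which is non-zero in degree $2m-r_\gamma<m\leq-\pair ZZ$. So $\cS_V\notin\pD^{\geq0}$.

Finally, assume (a). Exactness is then clear. By Lemma~\ref{L:upper}, the natural map
\[
\RHom(\cS,\cS)\otimes^L_{\tW}V\to\RHom(\cS,\cS_V)
\]
is an isomorphism for free $V$. It is therefore an isomorphism for projective $V$, and hence for all $V$. By Theorem~\ref{T:ext}, each $\Ext^i(\cS,\cS)$ is a free $\Ql[\tW]$-module, so $\Hom(\cS,\cS_V)=V$. Presenting $V'$ by free modules, we obtain $\Hom(\cS_{V'},\cS_V)=\Hom_{\tW}(V',V)$.
\end{proof}

\section{The main theorem}\label{S:main}

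\begin{proof}[Proof of Theorem~\ref{T:main}]
Part (a) is Proposition~\ref{P:t} together with Theorem~\ref{T:comp}. Part (b) is Theorem~\ref{T:perv}, which applies to $U=\fC_{\leq0}$ by \S\ref{P:chev}(d). Part (c) is Theorem~\ref{T:ext}, and part (e) is Theorem~\ref{T:coinv}.

The first assertion of (d) is Theorem~\ref{T:rs}. It implies that no non-zero perverse sheaf vanishes on the regular semisimple locus, so every perverse sheaf is the intermediate extension of its restriction. By (b), the equivalence applies to $\cS$ and $\cS_\tn$. This gives $\cS\simeq j_*\cS_\bullet$ and $\cS_\tn\simeq j_*\cS_{\tn,\bullet}$, and identifies the Ext algebras.
\end{proof}

\appendix
\section{Flatness of the Chevalley morphism}\label{S:flat}

In this appendix $p$ is not a torsion prime for $G$ in the sense of \cite{St}, and $\fD\neq0$.

\begin{para}{\bf Regular elements.}
By \cite[Proposition 4.2.6]{BC}, the restriction of $\chi$ to the open $\cO$-subscheme $\fg^{\mathrm{reg}}\subset\fg$ is smooth of relative dimension $\dim G-r$ and surjective. Moreover, each of its geometric fibers is a single $G$-orbit. In particular, $\fc$ is smooth over $\cO$. Since $\cO[\fc]$ is positively graded, it follows that $\fc\simeq\mathbb A^r_\cO$.
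\end{para}

\begin{lemma}\label{L:reg}
Every $x\in\fg(\cO)$ with $\fD(x)\neq0$ is $G(K)$-conjugate to an element of $\fI$ with regular reduction.
\end{lemma}

\begin{proof}
By Hensel's lemma, there is an $x'\in\fg^{\mathrm{reg}}(\cO)$ with $\chi(x')=\chi(x)$. After conjugating by $G(\cO)$, we may assume that $x'\in\fI$. The element $x$ is regular semisimple over $K$, so $x$ and $x'$ are conjugate over $\overline K$. The centralizer of $x$ is smooth, and its neutral component is a maximal torus. It is connected because the characteristic of $K$ is not a torsion prime \cite[Theorem 3.14]{St}. So the transporter from $x$ to $x'$ is a torsor under a $K$-torus. Such a torsor is trivial, since $\kappa$ is algebraically closed \cite[Chapter X, \S7]{Ser}.
\end{proof}

\begin{lemma}\label{L:sat}
Let $Z\subset\fI$ be a closed cylinder which contains every element of $\fI$ that is $G(K)$-conjugate to one of its points. Then the union $Z^{\mathrm{top}}$ of its irreducible components of maximal dimension has the same property.
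\end{lemma}

\begin{proof}
Each component of $Z$ is $I$-stable, and elements of length zero permute the components of $Z^{\mathrm{top}}$. By \eqref{E:convex}, it therefore suffices to show that $\Ad(P)Z'\cap\fI\subset Z^{\mathrm{top}}$, where $Z'$ is a component of $Z^{\mathrm{top}}$ and $P=I\cup I\sigma I$ for a simple reflection $\sigma$.

Since $P/I$ is a projective line, $X=\Ad(P)Z'$ is a closed irreducible cylinder in $\operatorname{Lie}(P)$ containing $Z'$. We have $X\cap\fI\subset Z$. If $X=Z'$, we are done. Otherwise $\dim X\geq\dim Z+1$. As $\fI$ is a hyperplane in $\operatorname{Lie}(P)$, every component of $X\cap\fI$ has dimension at least $\dim Z$. So it is a component of $Z^{\mathrm{top}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:flat}]
Fix $n\geq1$ and $a\in\fc(\cO/\varpi^n)$. Let $Z'\subset\cL^+\fg$ be the locus where $\chi\equiv a$ modulo $\varpi^n$, and put $Z=Z'\cap\fI$. We claim that $\dim Z\leq-nr$.

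First consider the open part $Z^{\mathrm{reg}}\subset Z$ of elements with regular reduction. Its image in $\fb_\kappa$ has codimension at least $r$, because $\pi$ is finite. Over each point of this image, $Z$ has codimension $(n-1)r$ in the fiber of $\fI\to\fb_\kappa$, because $\chi$ is smooth there. So $\dim Z^{\mathrm{reg}}\leq-nr$.

If $Z\neq\emptyset$, then $Z^{\mathrm{top}}$ contains a coset of a lattice, and hence a point with $\fD\neq0$. By Lemmas~\ref{L:reg} and \ref{L:sat}, it meets $Z^{\mathrm{reg}}$. So $\dim Z=\dim Z^{\mathrm{reg}}$, which proves the claim.

Next, $Z'=\Ad(\cL^+G)Z$ and $Z$ is $I$-stable. Therefore
\[
\dim Z'\leq\dim Z+\dim(G_\kappa/B_\kappa)\leq\dim\cL^+\fg-nr.
\]
Thus all fibers of $\cL_n^+\fg\to\cL^+_n\fc$ and of $\fI/\varpi^n\cL^+\fg\to\cL^+_n\fc$ have codimension at least $nr=\dim\cL^+_n\fc$. These maps are polynomial maps between affine spaces, or perfections of such maps. They are flat by the miracle flatness criterion, and because perfection preserves flatness \cite[Lemma 3.4]{BS}. The assertion for arc spaces follows by passing to the limit.
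\end{proof}

\begin{example}\label{E:pgl2}
Let $p=2$, let $\cO$ be the ring of Witt vectors of $\kappa$, and let $G=\mathrm{PGL}_2$. Then $\fc=\mathbb A^1$ and $\chi=\operatorname{tr}^2-4\det$. Every square in $\cO/4$ is a Teichm\"uller representative. So the image of $\cL_2^+\fg\to\cL^+_2\fc\simeq\mathbb A^2$ is a line, and this morphism is not flat.
\end{example}

\end{document}
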